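\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\res}{{\rm res}}

\begin{document}

\title{Sharp Strichartz estimates for magnetic Schr\"odinger operators on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

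\begin{abstract}
We prove $L^p$ Strichartz estimates on the standard torus $\T^d$, $d\ge2$, for Schr\"odinger operators with arbitrary smooth periodic magnetic and electric potentials. For $2\le p\le 2(d+2)/d$ the loss is $\frac{d-1}4(\frac12-\frac1p)+\epsilon$ derivatives, and this is optimal for an open dense set of magnetic potentials. For $p\ge 2(d+5)/(d+1)$ the loss is the same as in the theorem of Bourgain and Demeter for the Laplacian, and is again optimal. The proof combines resonant normal forms with an iteration of decoupling inequalities in decreasing dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

The study of the periodic Strichartz estimates
\begin{equation}\label{str}
\|e^{-itH}f\|_{L^p([0,1]\times\T^d)}\le C\|f\|_{H^s(\T^d)}\ ,\qquad \T^d:=\R^d/(2\pi\Z)^d\ ,
\end{equation}
was started by Bourgain \cite{Bou93}, and they are the basis of the low regularity theory of nonlinear Schr\"odinger equations on tori. For $H=-\Delta$ the optimal exponent was found by Bourgain and Demeter \cite{BD15}. Their decoupling theorem gives \eqref{str} for all $s>\max\{0,\frac d2-\frac{d+2}p\}$; see \cite{KV16,HK24} for results at the endpoint. In particular the loss is arbitrarily small up to the critical exponent $p=2(d+2)/d$. A smooth electric potential can be added by Duhamel's formula, and rough ones are considered in \cite{BBZ13,HS22}.

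This paper is concerned with the operator
\begin{equation}\label{H}
H=(D+A(x))^2+V(x)\ ,\qquad D:=-i\nabla\ ,
\end{equation}
where $A$ is a smooth periodic magnetic potential. At frequency $N$ the magnetic term has size $N$, so it is a perturbation only for times of order $1/N$. As far as we know, the best estimate available for \eqref{H} is the one given by the semiclassical argument of Burq, G\'erard and Tzvetkov \cite{BGT04}, which works on every compact manifold and tolerates first order terms (see also \cite{MZ}). At the critical exponent and above it, this estimate loses $1/p$ derivatives more than that of Bourgain and Demeter. One cannot expect to remove the difference entirely: Le Balc'h, Niu and Sun \cite{LNS} showed that on $\T^2$ a magnetic potential can destroy observability, by making solutions concentrate near closed geodesics (compare \cite{MR18}). The problem is thus to find the true loss.

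We solve this problem, in every dimension, for all $p$ up to and including the critical exponent, and for all $p\ge2(d+5)/(d+1)$. In the first range the answer is $\frac{d-1}4(\frac12-\frac1p)$. In the second range the magnetic potential costs nothing. For example, the loss in $L^4$ is $1/16$ on $\T^2$ and $1/4$ on $\T^3$, whereas \cite{BGT04} gives $1/4$ and $1/2$. Between the two ranges we improve on \cite{BGT04}, but we do not determine the optimal exponent.

The proof uses the quantum version of Nekhoroshev's theory \cite{Nek77}, developed for periodic operators by Parnovski and Sobolev \cite{PS10} and by Bambusi, Langella and Montalto \cite{BLM1,BLM2}. In this theory $H$ is conjugated to a block diagonal operator, each block being associated with a space $E$ of resonant integer vectors. Each block is in turn an operator in the resonant variables only \cite{BLM1}. For a first order perturbation, however, the generators of the conjugation have positive order, and one cannot use it to transfer $L^p$ bounds. We therefore use the normal form only locally in frequency, with the momenta orthogonal to $E$ frozen. The conjugation then acts separately on each subtorus parallel to $E$. Hence it is an \emph{isometry} for the norm which is $L^2$ along $E$ and $L^p$ across $E$, and in this norm we can decouple the nonresonant variables. We do this scale by scale. As the scale decreases, weaker and weaker resonances become visible, $E$ grows, and the dimension in which we decouple drops.

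A second difficulty is the passage from $L^p$ to $L^2$ in the resonant variables. The blocks have diameter about $N^{1/2}$, and Bernstein's inequality at that scale would give twice the optimal loss. We reach the scale $N^{1/4}$ by a refined decoupling inequality for wave packets which follow the classical trajectories. This is a variant of the inequality of Guth, Iosevich, Ou and Wang \cite{GIOW} and of its variable coefficient form \cite{ILX}.

\vskip10pt
\noindent
Part I contains the statements. The estimates are in Section \ref{s:main}, and the decomposition of frequency space is in Section \ref{s:zones}. Part II contains the proofs. Section \ref{s:nf} deals with the normal form and Section \ref{s:dec} with decoupling. The two are combined in Section \ref{s:iter}, and optimality is proved in Section \ref{s:quasi}. Two elementary lemmas are proved in Appendix \ref{app}.

\vskip25pt
\noindent{\Large\bf PART I: Statements}

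\section{The Strichartz estimates}\label{s:main}

\subsection{Preliminaries}

Let $d\ge2$, $A\in C^\infty(\T^d;\R^d)$ and $V\in C^\infty(\T^d;\R)$. No smallness is assumed. We write
$$
H=-\Delta+B\ ,\qquad B:=A\cdot D+D\cdot A+V_0\ ,\qquad V_0:=|A|^2+V\ .
$$
By elliptic regularity the unitary group $e^{-itH}$ is uniformly bounded on every $H^s$. For $2\le p<\infty$ and $1\le n\le d$ we put
\begin{equation}\label{ac}
a:=\frac12-\frac1p\ ,\qquad c_n:=\max\Big\{0,\ na-\frac2p\Big\}\ .
\end{equation}
Thus $c_d$ is the exponent of Bourgain and Demeter.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
The estimate \eqref{str} holds for the operator \eqref{H} whenever $s>s(p):=\max\{c_d,\ \frac{c_d}2+\frac{d-1}4a\}$. In particular
$$
s(p)=\begin{cases}
\dfrac{d-1}4\Big(\dfrac12-\dfrac1p\Big)&\text{if }\ 2\le p\le\dfrac{2(d+2)}d\ ,\\[3mm]
\dfrac d2-\dfrac{d+2}p&\text{if }\ p\ge\dfrac{2(d+5)}{d+1}\ .
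\end{cases}
$$
\end{theorem}

\begin{theorem}\label{sharp}
Assume that \eqref{str} holds. Then $s\ge c_d$. If moreover
\begin{equation}\label{aver}
\bar A(y):=\frac1{2\pi}\int_0^{2\pi}A_d(y,x_d)\,dx_d
\end{equation}
is a Morse function on $\T^{d-1}$, then $s\ge\frac{d-1}4a$.
\end{theorem}

\begin{remark}
The condition on \eqref{aver} defines an open dense set of potentials $A$. For these, Theorem \ref{main} is optimal up to the endpoint in both displayed ranges, and the estimate of Bourgain and Demeter is false for $2<p<6(d+3)/(3d+1)$.
\end{remark}

\begin{remark}
If $H\phi=\lambda^2\phi$ with $\lambda\ge1$, Theorem \ref{main} gives $\|\phi\|_{L^p}\le C_\epsilon\lambda^{s(p)+\epsilon}\|\phi\|_{L^2}$. For $p\le2(d+2)/d$ the exponent $s(p)$ is half of Sogge's exponent \cite{Sog88}.
\end{remark}

\begin{remark}
The proof uses that the orthogonal complement of a rational subspace is rational. We make no claim for irrational tori.
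\end{remark}

\begin{corollary}\label{nls}
Let $\ell$ be an integer, with $\ell\ge2$ if $d\ge3$ and $\ell\ge3$ if $d=2$. Then the equation $i\partial_tu=Hu\pm|u|^{2\ell}u$ is locally well posed in $H^s(\T^d)$ for all $s>\frac d2-\frac1\ell$.
\end{corollary}

This is the whole subcritical range. The estimates of \cite{BGT04} require $s>\frac d2-\frac1{2\ell}$.

\section{The partition and the localization theorem}\label{s:zones}

\subsection{Construction of the zones}

Fix a large integer $J$. Let $L$ run over the large powers of $2$, and put
\begin{equation}\label{scales}
N:=L^{4J}\ ,\qquad r:=N^{1/2}L^2\ ,\qquad \mu:=r^{1/2}=N^{1/4}L\ .
\end{equation}
We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $N$; it may depend on $A,V,p,J$. We write $X\lessapprox Y$ if $X\lesssim L^{C}Y$ with an exponent $C$ \emph{depending only on $d$ and $p$}. Since $J$ is arbitrary, Theorem \ref{main} follows by summation over $L$ from the estimate
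\begin{equation}\label{goal}
\|e^{-itH}f\|_{L^p([0,1]\times\T^d)}\lessapprox N^{s(p)}\|f\|_{L^2}
\end{equation}
for $f$ with frequencies in the shell $2^{-4J}N<|\xi|\le N$.

\begin{definition}
Let $\xi\in\R^d$ and $K\ge1$. Put $E_0:=\{0\}$. For $j=1,\dots,d$ choose $k_j$ minimizing $|\xi\cdot k|$ among the $k\in\Z^d\setminus E_{j-1}$ with $|k|\le K$, and put
$$
E_j:={\rm span}_\R\{k_1,\dots,k_j\}\ ,\qquad \varrho_j:=|\xi\cdot k_j|\ .
$$
We call these the \emph{resonance data} of $\xi$ at order $K$.
\end{definition}

We denote by $\pi_E$ the orthogonal projection on a subspace $E$, and we put $C_0:=2d+1$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{geom}
For $K$ large one has $\varrho_1\le\dots\le\varrho_d\le|\xi|$ and $|\pi_{E_j}\xi|\le K^{C_0}\varrho_j$. There are orthogonal vectors $v_j\in\Z^d$, depending only on $k_1,\dots,k_d$, such that $|v_j|\le K^{C_0}$ and $E_j={\rm span}_\R\{v_1,\dots,v_j\}$.
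\end{lemma}

Take $K=L$, and let $\rho_j$ be the largest power of $L$ not exceeding $\max\{\varrho_j,N^{3/4}\}$.

\begin{definition}[Zones]
A \emph{zone} $\cZ$ is a nonempty set formed by all the points $\xi\in\Z^d$ of the shell with given $k_1,\dots,k_d$ and given $\rho_1,\dots,\rho_d$.
\end{definition}

The number of zones is $\lessapprox1$, so it is enough to prove \eqref{goal} for $f$ with frequencies in one zone $\cZ$, which we fix. Put $\sigma_0:=\mu$ and
\begin{equation}\label{Rsigma}
R_j:=\min\{N,\ L^{C_0+1}\rho_j\}\ ,\qquad \sigma_j:=\min\{\mu,\ L^8N/\rho_j\}\ ,\qquad j=1,\dots,d\ .
\end{equation}
These are powers of $L$. The $R_j$ are nondecreasing and the $\sigma_j$ are nonincreasing. By Lemma \ref{geom}, for $\xi\in\cZ$,
\begin{equation}\label{sizes}
|\pi_{E_j}\xi|\le R_j\ ,\qquad R_d=N\ ,\qquad N\lessapprox R_j\sigma_j\lessapprox N\ ,\qquad 1\le\sigma_d\lessapprox1\ .
\end{equation}
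Let $m_0$ be the largest index with $\sigma_{m_0}=\mu$. For $J$ large one has $m_0\le d-1$. If $m_0\le m\le d-1$, then $\sigma_{m+1}=L^8N/\rho_{m+1}$ and $\rho_{m+1}>N^{3/4}\ge rL$, and therefore
\begin{equation}\label{nonres}
|\xi\cdot k|\ge\rho_{m+1}\qquad\forall\xi\in\cZ\ ,\quad\forall k\in\Z^d\setminus E_m\ ,\ |k|\le L\ .
\end{equation}

\subsection{Localization in frequency}

Initial data will be normalized by $\|f\|_{L^2}\le1$. A function is \emph{negligible} if each of its Sobolev norms in $x$ is $O(N^{-q})$ for every $q$, uniformly for $t\in[0,1]$. It has frequencies \emph{essentially in} a set $S$ if it differs by a negligible function from one with frequencies in $S$.

\begin{theorem}[Localization Theorem]\label{loc}
Let $\xi\in\cZ$. Then $e^{-itH}e^{i\xi\cdot x}$ has frequencies essentially in the set of the $\xi'$ such that
\begin{enumerate}
\item $|\xi'-\xi|\le r/L$;
\item $|\pi_{E_m^\perp}(\xi'-\xi)|\le\sigma_{m+1}$ for all $m_0\le m\le d-1$.
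\end{enumerate}
\end{theorem}

\begin{remark}
Item 1 is in substance contained in the block decomposition of \cite{BLM1,BLM2}. Item 2 gives a separate bound for each step of the flag $E_0\subset\dots\subset E_d$. The relation $R_j\sigma_j\lessapprox N$ says that the drift is large only in directions in which the zone is thin. This compensation gives the free exponent for large $p$.
\end{remark}

\vskip25pt
\noindent{\Large\bf PART II: Proofs}

\section{Quantum normal form}\label{s:nf}

We need a local form of the constructions of \cite{PS10,BLM1}, in which the divisors do not depend on the momentum.

\begin{definition}
For $\lambda\ge1$, we denote by $\cS_\lambda$ the class of the families of operators
$$
P=\sum_{k\in\Z^d}e^{ik\cdot x}p_k(D)\ ,\qquad |\partial^\alpha p_k(\xi)|\le C_{\alpha,q}\lambda^{-|\alpha|}\jap k^{-q}\quad\forall\alpha,q\ ,\ \forall\xi\in\R^d\ ,
$$
with constants independent of $N$. We call $P$ symmetric if it is so on $L^2(\R^d)$.
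\end{definition}

These operators are uniformly bounded on $L^2$ of any torus covering $\T^d$. From
$$
e^{ik\cdot x}p(D)\,e^{il\cdot x}\tilde p(D)=e^{i(k+l)\cdot x}p(D+l)\tilde p(D)
$$
one sees that $\cS_\lambda$ is an algebra and that
\begin{equation}\label{comm}
[\cS_\lambda,\cS_\lambda]\subset\lambda^{-1}\cS_\lambda\ ,\qquad [D_j,\cS_\lambda]\subset\cS_\lambda\ .
\end{equation}
Given a subspace $E$ and a number $K$, let $P^{\res}$ and $P^{\rm nr}$ be the parts of $P$ formed by the harmonics $|k|\le K$ with $k\in E$ and with $k\notin E$, respectively.

\begin{lemma}\label{nf}
Fix $\kappa>0$, and let $K=N^\kappa$, $1\le\lambda\le N$ and $\rho\ge\lambda K$. Let $\omega\in\R^d$ satisfy $|\omega\cdot k|\ge\rho$ for all $k\in\Z^d\setminus E$ with $|k|\le K$. Let $P\in\cS_\lambda$ be symmetric. Then for every $q$ there is a unitary operator $U$ with the following properties.
\begin{enumerate}
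\item One has
$$
U^*(2\omega\cdot D+\lambda^2P)U=2\omega\cdot D+\lambda^2Z+\cR\ ,
$$
where $Z=Z^{\res}\in\cS_\lambda$ is symmetric, $\|Z-P^{\res}\|\lesssim K^{-1}$ and $\|\cR\|\lesssim N^{-q}$.
\item With $\sigma:=1+\lambda^2/\rho$, the iterated commutators satisfy $\|{\rm ad}_D^\alpha U^{\pm1}\|\lesssim\sigma^{|\alpha|}$. Consequently, on normalized functions with frequencies $O(N)$, the operators $U^{\pm1}$ essentially move the frequencies by at most $\sigma K^{1/2}$.
\item If the symbols $p_k$ depend only on $\pi_E\xi$, so do the symbols of $Z$. In this case $\cR$ and all the ${\rm ad}_D^\alpha U^{\pm1}$ commute with multiplication by functions which are constant along $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the operator has been conjugated to
$$
2\omega\cdot D+\lambda^2Z+\lambda^2K^{-j}Q+\cR\ ,
$$
with $Z=Z^{\res}$ and $Q$ symmetric in $\cS_\lambda$, and $\|\cR\|\lesssim N^{-q}$. This holds for $j=0$ with $Z=0$ and $Q=P$. The harmonics $|k|>K$ of $Q$ have norm $O(N^{-\infty})$, and we put them in $\cR$. If $Q_k$ is the $k$-th harmonic of $Q$, define
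$$
G:=i\lambda^2K^{-j}\sum_{k\notin E,\ |k|\le K}\frac{Q_k}{2\omega\cdot k}\ \in\ K^{-j}\frac{\lambda^2}\rho\,\cS_\lambda\ .
$$
Then $G$ is symmetric and $i[2\omega\cdot D,G]=-\lambda^2K^{-j}Q^{\rm nr}$. By \eqref{comm}, commutation with $G$ maps $\cS_\lambda$ to $K^{-j-1}\cS_\lambda$. Expand the conjugation by $e^{iG}$ in iterated commutators, by Taylor's formula. If the order is large, the integral remainder has norm $O(N^{-q})$, because $e^{isG}$ is unitary. We obtain the same form with $j+1$ in place of $j$ and $Z+K^{-j}Q^{\res}$ in place of $Z$. Item 1 follows after a bounded number of steps.

By \eqref{comm} we have $\|{\rm ad}_D^\alpha G\|\lesssim\sigma$. Repeated use of
$$
[D_j,e^{iG}]=i\int_0^1e^{isG}[D_j,G]e^{i(1-s)G}\,ds
$$
gives the bound in Item 2. It implies that the matrix element of $U^{\pm1}$ between the frequencies $\xi$ and $\xi'$ is $O(\jap{(\xi-\xi')/\sigma}^{-\infty})$, which gives the second assertion. All the operations above preserve the properties in Item 3.
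\end{proof}

We compare $H$ with a model operator. Take $\chi\in C_c^\infty(\{|\eta|<2\})$, real and equal to $1$ for $|\eta|\le1$. Take a smooth $\varphi$ which equals $|\eta|^2$ for $|\eta|\le1$, is at least $1$ elsewhere, and is constant for $|\eta|\ge2$. For $|\omega|\le N$ and $N^{1/2}\le\lambda\le N$, put $\eta:=(D-\omega)/\lambda$ and
\begin{equation}\label{model}
H_{\omega,\lambda}:=2\omega\cdot D-|\omega|^2+\lambda^2P\ ,\qquad P:=\varphi(\eta)+\lambda^{-2}\chi(\eta)B\chi(\eta)\ .
\end{equation}
The second term of $P$ belongs to $N\lambda^{-2}\cS_\lambda$. If $v$ is normalized and has frequencies essentially in $|\eta|\le3/4$, then $(H-H_{\omega,\lambda})v$ is negligible.

\begin{proof}[Proof of Theorem \ref{loc}]
\emph{Item 1.} Let $K=N^\kappa$, with $\kappa$ so small that $K^{(C_0+3)(d+1)}\le L$. In this part of the proof we use the resonance data of $\xi$ at order $K$. The $d+1$ intervals $[\lambda K^{-C_0-1},2\lambda K)$, with $\lambda=N^{1/2}K^{(C_0+3)i}$ and $i=1,\dots,d+1$, are disjoint. Fix $\lambda$ such that the corresponding interval contains no $\varrho_j$. Let $E$ be spanned by the $k_j$ for which $\varrho_j$ lies below this interval, and let $\omega:=\xi-\pi_E\xi$. By Lemma \ref{geom} we have $|\omega-\xi|\le\lambda/K$. Hence $|\omega\cdot k|\ge\lambda K$ for $k\notin E$, $|k|\le K$.

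Apply Lemma \ref{nf} to \eqref{model} with $\rho=\lambda K$. Since $\omega\perp E$, the operator $Z$ commutes with $\omega\cdot D$. Moreover $Z=\varphi(\eta)+Z_1$, where $\|Z_1\|\lesssim K^{-1}$ and $Z_1$ moves frequencies by at most $K$. We claim that, uniformly in $s\in\R$,
\begin{equation}\label{barrier}
\big\|1_{|\eta|\ge2/3}\,e^{-isZ}\,1_{|\eta|\le1/6}\big\|=O(N^{-\infty})\ .
\end{equation}
Let $\delta=1/100$, and let $\Pi$ be the spectral projector of $Z$ on an interval $[e-\delta,e+\delta)$. Let $S$ be a set of frequencies on which $|\varphi-e|\ge2\delta$, and let $S'$ be its $K$-neighbourhood. The identity
$$
(\varphi-e)1_S\Pi=1_S\Pi(Z-e)\Pi-1_SZ_11_{S'}\Pi
$$
gives $\delta\|1_S\Pi\|\lesssim K^{-1}\|1_{S'}\Pi\|$. Since $K/\lambda\to0$, this can be iterated any fixed number of times if $|\varphi-e|\ge3\delta$ on $S$, and then $\|1_S\Pi\|=O(N^{-\infty})$. For each $e$, one of the two sets in \eqref{barrier} has this property. The spectrum of $Z$ is covered by a bounded number of such intervals, so \eqref{barrier} follows.

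The operators $U^{\pm1}$ essentially move frequencies by $O(\lambda K^{-1/2})$. As $q$ is arbitrary, the part of $v:=e^{-itH_{\omega,\lambda}}e^{i\xi\cdot x}$ in $|\eta|>3/4$ is $O(N^{-\infty})$ in $L^2$. It is negligible, because $v$ has frequencies in $|\eta|\le2$. By Duhamel's formula $e^{-itH}e^{i\xi\cdot x}-v$ is negligible. Since $\lambda\le r/L$, Item 1 follows.

\emph{Item 2.} By Item 1 and Duhamel's formula we can replace $H$ with $H_{\xi,r}$. By \eqref{nonres}, Lemma \ref{nf} applies with $K=L$, $E=E_m$ and $\rho=\rho_{m+1}$. The normal form commutes with $\pi_{E_m^\perp}D$. The operators $U^{\pm1}$ essentially move frequencies by $O(L^{1/2}r^2/\rho_{m+1})=O(\sigma_{m+1}/L^3)$. This proves Item 2.
\end{proof}

\section{Decoupling}\label{s:dec}

\subsection{Approximate solutions}

We recall Theorem 1.1 of \cite{BD15} in a rescaled form. In this subsection $\theta$ runs over cubes of a grid of side $M$ in $\R^n$ which lie in a ball of radius $\Lambda M$, and $C\theta$ is a fixed concentric dilate of $\theta$.

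\begin{theorem}[Bourgain--Demeter]\label{BD}
Let $F_\theta$ be functions on $\R^{1+n}$ with Fourier support in $\{(\tau,\xi):\ \xi\in C\theta,\ |\tau+|\xi|^2|\le CM^2\}$. Then, for every $\epsilon>0$,
$$
\Big\|\sum_\theta F_\theta\Big\|_{L^p}\lesssim\Lambda^{c_n+\epsilon}\Big(\sum_\theta\|F_\theta\|_{L^p}^2\Big)^{1/2}\ .
$$
\end{theorem}

\begin{lemma}\label{approx}
Let $\Omega$ be $\R^n$ or a flat $n$-torus, and let $I$ be an interval with $|I|\ge M^{-2}$. Let $v_\theta$ be functions on $I\times\Omega$, with values in a Hilbert space or in an $L^p$ space, and with spatial frequencies in $C\theta$. Then, with norms in $L^p(I\times\Omega)$ and uniformly in $\Omega$,
$$
\Big\|\sum_\theta v_\theta\Big\|\lesssim\Lambda^{c_n+\epsilon}\Big(\sum_\theta\|v_\theta\|^2+M^{-4}\|(i\partial_t+\Delta)v_\theta\|^2\Big)^{1/2}\ .
$$
\end{lemma}

\begin{proof}
Consider scalar functions first. Let $f_\theta$ have frequencies in $C\theta$. After a Galilei transformation, $e^{it\Delta}$ acts on $f_\theta$ by convolution with a kernel of $L^1$ norm $\lesssim\jap{M^2t}^{n+1}$. Apply Theorem \ref{BD} to $\psi(M^2(t-s))e^{i(t-s)\Delta}f_\theta$, where $\hat\psi\in C_c^\infty$ and $|\psi|\ge1$ on $[-2,2]$. In the periodic case multiply also by a spatial cutoff of the same kind, whose width tends to infinity. For an interval $I'\ni s$ with $M^{-2}\le|I'|\le2M^{-2}$ we get
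\begin{equation}\label{free}
\Big\|\sum_\theta e^{i(t-s)\Delta}f_\theta\Big\|_{L^p(I'\times\Omega)}\lesssim\Lambda^{c_n+\epsilon}|I'|^{1/p}\Big(\sum_\theta\|f_\theta\|_{L^p}^2\Big)^{1/2}\ .
\end{equation}
Put $G(s)^2:=\sum_\theta\|v_\theta(s)\|_{L^p}^2+M^{-4}\|(i\partial_t+\Delta)v_\theta(s)\|_{L^p}^2$. Write Duhamel's formula from the time $s\in I'$, use \eqref{free}, and average in $s$. This gives
$$
\Big\|\sum_\theta v_\theta\Big\|_{L^p(I'\times\Omega)}\lesssim\Lambda^{c_n+\epsilon}|I'|^{1/p-1}\int_{I'}G\le\Lambda^{c_n+\epsilon}\|G\|_{L^p(I')}\ .
$$
Sum the $p$-th powers over a partition of $I$ and use Minkowski's inequality.

For values in $L^p(Y)$, apply the scalar result at each point of $Y$ and use Minkowski's inequality again. A Hilbert space embeds isometrically in an $L^p$ space by means of Gaussian variables.
\end{proof}

If the frequencies of $v_\theta$ are only essentially in $C\theta$, we apply the lemma to smooth frequency truncations, at the price of a negligible error.

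\subsection{Wave packets}

Let $W(t,x)$ be real and smooth on $[-1,1]\times\R^d$, with
\begin{equation}\label{subq}
\|\nabla_x^2W\|\le\tfrac1{16}\ ,\qquad|\partial_x^\alpha W|\le C_\alpha\quad\text{for }|\alpha|\ge2\ .
\end{equation}
\emph{No bound on the time derivatives is assumed.} Fix a Schwartz function $\phi$. For $T=(x_T,\xi_T)\in\R^{2d}$, let $(x_T(t),\xi_T(t))$ solve $\dot x=2\xi$, $\dot\xi=-\nabla W$ with initial datum $T$. Let $\phi_T$ solve
$$
i\partial_t\phi_T=(-\Delta+W)\phi_T\ ,\qquad\phi_T(0,x)=e^{i\xi_T\cdot(x-x_T)}\phi(x-x_T)\ .
$$
Put $w_T(t,x):=\jap{x-x_T(t)}^{-d-1}$. The following facts are standard (see e.g.\ \cite{KT05}), and are proved in Appendix \ref{app}.

\begin{lemma}\label{packets}
\begin{enumerate}
\item Let $(X,\Xi)$ be a trajectory, and let $\dot S=|\Xi|^2-W(t,X)$. The substitution $u=e^{i(\Xi\cdot(x-X)+S)}\tilde u(t,x-X)$ transforms $i\partial_tu=(-\Delta+W)u$ into the same equation with a potential $\tilde W$ such that $|\tilde W|\lesssim|x|^2$.
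\item If $(X,\Xi)$ is the trajectory of $T$, then $\tilde\phi_T(t)$ is bounded in the Schwartz space, uniformly in $T$ and $t$.
\item The difference $(\delta x,\delta\xi)$ of two trajectories satisfies, for $|t|\le1$,
\begin{equation}\label{two}
|\delta\xi(t)-\delta\xi(0)|\le\tfrac12|\delta\xi(0)|+|\delta x(t)|\ ,\qquad|\delta x(0)|\le2|\delta x(t)|+8|\delta\xi(0)|\ .
\end{equation}
\end{enumerate}
\end{lemma}

The next result is a refined decoupling inequality in the sense of \cite{GIOW}. For the flat case with weights see \cite{CLPY} and \cite[Section 3]{End}. For variable coefficients see \cite{BHS,ILX}, where the phase is smooth in all the variables. We give a proof because our potential oscillates rapidly in time.

\begin{theorem}\label{refined}
Let $\Lambda\ge2$, and let $\cP\subset\pi\Z^d\times\Z^d$ consist of points with $|T|\lesssim\Lambda$. For all $b_T\in\mathbb C$, $\nu_T>0$ and $\epsilon>0$ one has, with norms on $[-1,1]\times\R^d$,
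\begin{equation}\label{ref}
\Big\|\sum_{T\in\cP}b_T\phi_T\Big\|_{L^p}^p\lesssim\Lambda^{pc_d+\epsilon}\Big\|\sum_{T\in\cP}\nu_Tw_T\Big\|_{L^\infty}^{\frac p2-1}\sum_{T\in\cP}|b_T|^p\nu_T^{1-\frac p2}\ .
\end{equation}
\end{theorem}

\begin{proof}
By homogeneity we can assume that the $L^\infty$ norm and the last sum in \eqref{ref} are both equal to $1$. Then $\nu_T\le1$ and $|b_T|\le1$. Fix a large integer $\ell$. Let $M_0>\dots>M_\ell$ be powers of $2$ with $M_i\simeq\Lambda^{2^{-i}}$, and put $h:=M_\ell$. Take a cube of side $M_0$ containing all the $\xi_T$, and subdivide it dyadically. For each cube $\theta$ containing some $\xi_T$, put
$$
u_\theta:=\sum_{\xi_T\in\theta}b_T\phi_T\ ,\qquad\fn_\theta:=\sum_{\xi_T\in\theta}\Big(\nu_Tw_T+\frac1{\#\cP}\Big)\ ,\qquad\mathcal I_\theta:=\iint|u_\theta|^p\,\fn_\theta^{1-p/2}\ .
$$
We have $\Lambda^{-2d}\lesssim\fn_\theta\le2$, so errors $O(\Lambda^{-\infty})$ in $u_\theta$ are harmless, and we omit them. We claim that, if $\theta$ has side $M=M_i$ and $\theta'$ runs over its subcubes of side $M'=M_{i+1}$, then
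\begin{equation}\label{step}
\mathcal I_\theta\lesssim h^C(M')^{pc_d}\sum_{\theta'}\mathcal I_{\theta'}\ ,\qquad C=C(d,p)\ .
\end{equation}

Fix a time interval $I$ of length $(M')^{-2}\simeq M^{-1}$ and a time $t_0\in I$. By \eqref{two}, two trajectories with initial momenta in $\theta$ satisfy $|\delta\dot x|\lesssim M+|\delta x|$. Hence $\jap{\delta x(t)}\simeq\jap{\delta x(t_0)}$ on $I$. Among the trajectories of the packets in $u_\theta$, choose a maximal family $(X_j,\Xi_j)$ whose positions at time $t_0$ are $h$-separated. Put
$$
\cT_j(R):=\{(t,x):\ t\in I,\ |x-X_j(t)|\le Rh\}\ .
$$
For a suitable constant $R$, the function $u_\theta$ is negligible outside the tubes $\cT_j(R)$. The tubes $\cT_j(3R)$ have bounded overlap, and on each of them $\fn_\theta$ and the $\fn_{\theta'}$ are constant up to a factor $h^C$. Since $\fn_\theta=\sum\fn_{\theta'}$, H\"older's inequality gives
$$
\Big(\sum_{\theta'}\alpha_{\theta'}^2\Big)^{p/2}\le\fn_\theta^{p/2-1}\sum_{\theta'}\alpha_{\theta'}^p\,\fn_{\theta'}^{1-p/2}\qquad\forall\alpha_{\theta'}\ge0\ .
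$$
Thus \eqref{step} follows from
\begin{equation}\label{tube}
\|u_\theta\|_{L^p(\cT_j(R))}\lesssim h\,(M')^{c_d}\Big(\sum_{\theta'}\|u_{\theta'}\|_{L^p(\cT_j(3R))}^2\Big)^{1/2}\ .
\end{equation}

To prove \eqref{tube}, pass to the frame of $(X_j,\Xi_j)$ and put $v_{\theta'}:=\zeta(x/h)\tilde u_{\theta'}$. Here $\zeta$ is a smooth cutoff, equal to $1$ for $|x|\le R$ and supported in $|x|\le2R$. Only the packets with $|x_T(t)-X_j(t)|\lesssim h$ contribute. Their relative momenta $\xi_T(t)-\Xi_j(t)$ are $O(M)$ and vary by $O(h)$ on $I$. By \eqref{two} and $h\le M'$, those coming from $\theta'$ lie in a ball of radius $O(M')$, and these balls have bounded overlap as $\theta'$ varies. After a bounded enlargement, they essentially contain the frequencies of the $v_{\theta'}$. Finally,
$$
(i\partial_t+\Delta)v_{\theta'}=\tilde Wv_{\theta'}+[\Delta,\zeta(x/h)]\tilde u_{\theta'}\ .
$$
Apply Bernstein's inequality to $\tilde u_{\theta'}$ multiplied by a larger cutoff. It shows that the $L^p$ norm of the right hand side is $\lesssim(h^2+M)\|u_{\theta'}\|_{L^p(\cT_j(3R))}$, and $h^2+M\lesssim(M')^2$. So Lemma \ref{approx}, applied to a bounded number of subfamilies, gives \eqref{tube}.

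Now let $\theta$ have side $h$. By \eqref{two}, trajectories with the same initial momentum remain separated, so $\sum_{\xi_T\in\theta}w_T\lesssim h^d$. Since $|\phi_T|\lesssim w_T^2$, H\"older's inequality gives $|u_\theta|^p\lesssim h^{dp}\sum_{\xi_T\in\theta}|b_T|^pw_T^{p+1}$. Using $\fn_\theta\ge\nu_Tw_T$ we find
$$
\mathcal I_\theta\lesssim h^{dp}\sum_{\xi_T\in\theta}|b_T|^p\nu_T^{1-p/2}\ .
$$
We iterate \eqref{step} and use $M_1\cdots M_\ell\lesssim\Lambda$. The left hand side of \eqref{ref} is then $\lesssim h^{C\ell+dp}\Lambda^{pc_d}$, which proves the theorem if $\ell$ is large.
\end{proof}

\section{Iteration and dimensional reduction}\label{s:iter}

Let $x_1,\dots,x_d$ be orthonormal coordinates along the vectors $v_j$ of the zone $\cZ$. A function on $\T^d$ is periodic in $x_j$, with period $2\pi|v_j|\ge2\pi$. We lift all functions to the corresponding rectangular torus, which covers $\T^d$ with degree $\lessapprox1$. Given $0\le m\le d$, we write
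$$
y=(x_1,\dots,x_m)\ ,\qquad z=(x_{m+1},\dots,x_d)\ ,\qquad n=d-m\ ,
$$
and we put $\|g\|_{p,m}:=\|g\|_{L^p_zL^2_y}$.

\begin{definition}
Let $f$ range over the functions on $\T^d$ with $\|f\|_{L^2}\le1$ and frequencies in $\cZ$, and let $u=e^{-itH}f$, $t\in[0,1]$.
\begin{enumerate}
\item $\cA(M)$ is the smallest number $\ge1$ which bounds $\|u\|_{L^p_{t,x}}$ whenever the frequencies of $f$ lie in a cube of side $M$.
\item $\cC(m,M)$ is the smallest number $\ge1$ which bounds $\|u\|_{L^p_{t,z}L^2_y}$ whenever the frequencies of $f$ lie in a cube of side $r$ and their $z$-components lie in a cube of side $M$.
\end{enumerate}
\end{definition}

We have to estimate $\cA(N)$. We treat three ranges of scales in turn.

\subsection{From the scale $N$ to the scale $N^{1/2}$}

\begin{lemma}\label{step1}
Let $r\le M<N$, and let $m$ be the number of indices $j$ with $R_j\le M$. Then $\cA(LM)\lesssim L^{c_{d-m}+1/J}\cA(M)$.
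\end{lemma}

\begin{proof}
Split $f=\sum f_\theta$ according to cubes $\theta$ of side $M$ in $\xi_z$, and let $u_\theta=e^{-itH}f_\theta$. By \eqref{sizes} we have $|\xi_y|\le M$ on $\cZ$, so $\|u_\theta\|_{L^p}\lesssim\cA(M)\|f_\theta\|_{L^2}$. By Theorem \ref{loc}, $u_\theta$ has frequencies essentially in $\{|\xi_y|\le2M,\ \xi_z\in3\theta\}$. Hence, up to a negligible error,
$$
\|(i\partial_t+\Delta_z)u_\theta\|_{L^p}=\|(B-\Delta_y)u_\theta\|_{L^p}\lesssim(N+M^2)\|u_\theta\|_{L^p}\lesssim M^2\|u_\theta\|_{L^p}\ .
$$
Apply Lemma \ref{approx} with values in $L^p_y$, and use the orthogonality of the $f_\theta$.
\end{proof}

\subsection{From the scale $N^{1/2}$ to the scale $N^{1/4}$}

In this subsection $m=m_0$. Fix $\omega\in\cZ$, and let $\mathcal U(t,s)$ be the propagator of $-\Delta+W$, where
$$
W(t,x):=2\omega\cdot A(x+2t\omega)\ .
$$

\begin{lemma}\label{short}
For $\beta\in\mu\Z^n$, let $g_\beta$ be a function on $\T^d$ with frequencies in $\{|\xi|\lesssim r,\ |\xi_z-\beta|\lesssim\mu\}$. Then, for every $s$,
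$$
\Big\|\mathcal U(t,s)\sum_\beta g_\beta\Big\|_{L^p(\{|t-s|\le1/r\}\times\T^d)}\lessapprox r^{-1/p}\mu^{c_d+ma}\Big(\sum_\beta\|g_\beta\|_{p,m}^2\Big)^{1/2}\ .
$$
\end{lemma}

\begin{proof}
\emph{Decomposition in packets.} In this step we use the original coordinates of $\T^d$. Take a real $\vartheta\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\Z^d}\vartheta(\cdot-j)^2=1$. For $\xi\in\mu\Z^d$ put $\vartheta_\xi:=\vartheta((D-\xi)/\mu)$. The Fourier coefficients of $\vartheta_\xi g$ are given exactly by their Riemann sums on the grid $\frac\pi\mu\Z^d$. By Poisson summation, $g=\sum_\xi\vartheta_\xi^2g$ is therefore the periodization of
$$
\sum_Tb_T\,e^{i\xi_T\cdot(x-x_T)}\phi(\mu(x-x_T))\ ,\qquad b_T:=(\vartheta_{\xi_T}g)(x_T)\ .
$$
Here $\xi_T\in\mu\Z^d$, $x_T\in\frac\pi\mu\Z^d\cap[0,2\pi)^d$ and $\phi(x)=2^{-d}\int\vartheta(\zeta)e^{i\zeta\cdot x}d\zeta$. We take $g=\sum g_\beta$ and keep only the $T$ with $b_T\ne0$.

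Let the packets evolve on $\R^d$ from the time $s$. For $|t-s|\le1/r$ their trajectories satisfy $|\xi_T(t)|\lesssim r$ and $|x_T(t)|\lesssim1$. So only a bounded number of translates matter in the periodization, and it suffices to estimate the solution on $\R^d$. In the variables $(\mu^2(t-s),\mu x)$ the potential is $\mu^{-2}W$, and its spatial derivatives of order $\ge2$ are $O(N\mu^{-4})=O(L^{-4})$. Thus Theorem \ref{refined} applies with $\Lambda=\mu$ and $w_T=\jap{\mu(x-x_T(t))}^{-d-1}$.

\emph{The motion in $z$ is almost free.} Along a trajectory,
$$
\dot\xi_z=-2i\sum_kk_z\,(\omega\cdot\hat A_k)\,e^{2it\omega\cdot k}e^{ik\cdot x(t)}\ .
$$
The terms with $k\in E_m$ vanish, and those with $|k|>L$ are $O(N^{-\infty})$. In the others we integrate $e^{2it\omega\cdot k}$ by parts, using \eqref{nonres}, $|\dot x|\lesssim r$ and $|t-s|\le1/r$. We find that $\xi_z$ changes by $O(N/\rho_{m+1})=O(\mu)$.

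Assign $T$ to the class $\cP_{\beta\gamma}$, where $\beta\in\mu\Z^n$ and $\gamma\in\mu^{-1}\Z^n$ are nearest to the $z$-components of $\xi_T$ and $x_T$. For $T\in\cP_{\beta\gamma}$, the $z$-component of $x_T(t)$ is $\gamma+2(t-s)\beta+O(1/\mu)$. Consequently
\begin{equation}\label{overlap}
\sum_\gamma\ \max_{T\in\cP_{\beta\gamma}}w_T\lesssim1\qquad\forall\beta\ .
\end{equation}

\emph{Choice of the weights.} Put
$$
\fm_{\beta\gamma}^2:=\sum_{T\in\cP_{\beta\gamma}}|b_T|^2\ ,\qquad\Theta_\beta:=\Big(\sum_\gamma\fm_{\beta\gamma}^p\Big)^{2/p}\ ,\qquad\nu_T:=\Theta_\beta\frac{|b_T|^2}{\fm_{\beta\gamma}^2}\quad(T\in\cP_{\beta\gamma})\ .
$$
By \eqref{overlap} we have $\sum\nu_Tw_T\lesssim\sum\Theta_\beta$, and a direct computation gives $\sum|b_T|^p\nu_T^{1-p/2}=\sum\Theta_\beta$. Going back to the original variables, Theorem \ref{refined} bounds the norm in the statement by
\begin{equation}\label{Theta}
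C\mu^{c_d+1/J}\mu^{-(d+2)/p}\Big(\sum_\beta\Theta_\beta\Big)^{1/2}\ .
\end{equation}

\emph{Estimate of $\Theta_\beta$.} Let $g'$ be any function on $\T^d$. Up to a constant, the numbers $\vartheta_\xi g'(x)$ are the Fourier coefficients of the $\frac{2\pi}\mu\Z^d$-periodization of $g'(x-\cdot)\phi(\mu\,\cdot)$. By Parseval's identity,
$$
\sum_\xi|\vartheta_\xi g'(x)|^2\lesssim\mu^d\int_{\R^d}|g'(x')|^2\jap{\mu(x-x')}^{-3d-3}\,dx'\ .
$$
Sum over the points $x=x_T$ with a given $\gamma$. The sum of the kernels is $\lesssim\jap{y'}^{-d-1}\jap{\mu(z'-\gamma)}^{-d-1}$. With $F(z):=\|g'(\cdot,z)\|_{L^2_y}$, the result is thus at most
$$
C\mu^d\int_{\R^n}F(z')^2\jap{\mu(z'-\gamma)}^{-d-1}\,dz'\ .
$$
By H\"older's inequality, the $\ell^{p/2}$ norm of this quantity over $|\gamma|\lesssim1$ is $\lesssim\mu^{m+2n/p}\|g'\|_{p,m}^2$. Only the $g_{\beta'}$ with $|\beta'-\beta|\lesssim\mu$ contribute to $\fm_{\beta\gamma}$. Hence $\sum\Theta_\beta\lesssim\mu^{m+2n/p}\sum\|g_\beta\|_{p,m}^2$. We insert this in \eqref{Theta} and use $\frac m2+\frac np-\frac dp=ma$ and $\mu^2=r$.
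\end{proof}

\begin{lemma}\label{step2}
One has $\cA(r)\lessapprox\mu^{c_d+m_0a}\,\cC(m_0,\mu)$.
\end{lemma}

\begin{proof}
Let $\omega$ be one of the frequencies of $f$. The substitution $u=e^{i(\omega\cdot x-t|\omega|^2)}w(t,x-2t\omega)$ preserves all our norms and gives
$$
i\partial_tw=(-\Delta+W)w+B(t)w\ ,
$$
where $B(t)$ is $B$ with coefficients evaluated at $x+2t\omega$. Split $f$ according to the cubes of side $\mu$ in $\xi_z$ centered at $\omega_z+\beta$, and let $w=\sum w_\beta$ be the corresponding decomposition. By Theorem \ref{loc}, $w_\beta$ and $B(t)w_\beta$ essentially satisfy the frequency condition of Lemma \ref{short}. Moreover $\|B(t)w_\beta\|_{p,m}\lesssim r\|w_\beta\|_{p,m}$, up to a negligible error.

Use Duhamel's formula on intervals of length $1/r$ as in the proof of Lemma \ref{approx}, with Lemma \ref{short} in place of \eqref{free}. Up to a negligible error we get
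$$
\|w\|_{L^p_{t,x}}\lessapprox\mu^{c_d+m_0a}\Big(\sum_\beta\|w_\beta\|_{L^p_{t,z}L^2_y}^2\Big)^{1/2}\ .
$$
The lemma follows from the orthogonality of the initial data.
\end{proof}

\subsection{Below the scale $N^{1/4}$}

Here we freeze the $z$-momentum anew at each scale, in the manner of the iteration of Pramanik and Seeger \cite{PrS07}.

\begin{lemma}\label{step3}
Let $m_0\le m\le d-1$ and $\sigma_{m+1}\le M\le\mu/L$. Then
\begin{align}
\cC(m,LM)&\lesssim L^{c_{d-m}+1/J}\,\cC(m,M)\ ,\label{down}\\
\cC(m,\sigma_{m+1})&\lesssim\sigma_{m+1}^a\,\cC(m+1,\sigma_{m+1})\ .\label{bern}
\end{align}
\end{lemma}

\begin{proof}
In \eqref{bern}, Theorem \ref{loc} shows that the frequencies of the solution in the variable $x_{m+1}$ essentially lie in an interval of length $3\sigma_{m+1}$. So \eqref{bern} is Bernstein's inequality in this variable.

To prove \eqref{down}, let $\omega$ be one of the frequencies of $f$ and put $\eta:=D-\omega$. Split $f=\sum f_\theta$ according to cubes $\theta$ of side $M$ in $\xi_z$. By Theorem \ref{loc}, $u_\theta=e^{-itH}f_\theta$ has frequencies essentially in the set where $|\eta_y|\lesssim r$ and $\xi_z\in3\theta$. There one has $|\eta_z|\lesssim LM$. We write
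\begin{gather*}
H=2\omega\cdot D-|\omega|^2+H_y+|\eta_z|^2+B_z\ ,\qquad B_z:=A_z\cdot\eta_z+\eta_z\cdot A_z\ ,\\
H_y:=|\eta_y|^2+2\omega\cdot A+A_y\cdot\eta_y+\eta_y\cdot A_y+V_0\ .
\end{gather*}
Let $\chi_1\in C_c^\infty$ be real and equal to $1$ on a large ball. When acting on $u_\theta$, the operator $H_y$ can be replaced by $r^2P:=\chi_1(\eta_y/r)H_y\chi_1(\eta_y/r)$, with a negligible error. The operator $P$ belongs to $\cS_r$, and its symbols do not depend on $\xi_z$.

By \eqref{nonres} we can apply Lemma \ref{nf} with $\lambda=r$, $K=L$, $E=E_m$, $\rho=\rho_{m+1}$ and $q=0$. Here $\sigma\lesssim\sigma_{m+1}/L^4\le M/L^4$. The self-adjoint operator
$$
Y:=2\omega_y\cdot D_y-|\omega_y|^2+r^2Z
$$
acts only on the variable $y$ and does not depend on $z$. Put $v_\theta:=e^{itY}U^*u_\theta$. Since $2\omega_z\cdot D_z-|\omega_z|^2+|\eta_z|^2=-\Delta_z$, we have, up to a negligible term inside the bracket,
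\begin{equation}\label{veq}
(i\partial_t+\Delta_z)v_\theta=e^{itY}\Big(\cR U^*u_\theta+[U^*,|\eta_z|^2]u_\theta+U^*B_zu_\theta\Big)\ .
\end{equation}

Let $Q$ be a bounded operator on $L^2$ which commutes with multiplication by functions of $z$. Testing with characteristic functions of sets in $z$ gives $\|Qg(\cdot,z)\|_{L^2_y}\le\|Q\|\,\|g(\cdot,z)\|_{L^2_y}$ for almost every $z$. By Item 3 of Lemma \ref{nf}, the map $e^{itY}U^*$ is thus an isometry for $\|\cdot\|_{p,m}$, and the bounds on $\cR$ and ${\rm ad}_D^\alpha U^*$ hold in this norm too. Moreover
$$
[|\eta_z|^2,U^*]=\sum_{j>m}\Big(2[D_j,U^*]\eta_j+[D_j,[D_j,U^*]]\Big)\ .
$$
Up to a negligible error, the norm of the right hand side of \eqref{veq} is therefore
$$
\lesssim(1+\sigma LM+\sigma^2+LM)\|u_\theta\|_{p,m}\lesssim M^2\|u_\theta\|_{p,m}\ ,
$$
where we used $M\ge L^8$. The $z$-frequencies of $U^*u_\theta$ are essentially in $5\theta$, and $e^{itY}$ does not change them. We apply Lemma \ref{approx} to the $v_\theta$, with values in $L^2_y$. Since the isometry $e^{itY}U^*$ does not depend on $\theta$, this proves \eqref{down}.
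\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
By conservation of the $L^2$ norm, $\cC(d,M)\lessapprox1$. We apply Lemmas \ref{step1}, \ref{step2} and \ref{step3} along the powers of $L$. There are $O(J)$ steps, so the product of the factors $L^{1/J}$ is $\lessapprox1$. Since $\sigma_j=\mu$ for $j\le m_0$, we get
$$
\cA(N)\lessapprox\Big(\frac{R_1}r\Big)^{c_d}\ \prod_{m=1}^{d-1}\Big(\frac{R_{m+1}}{R_m}\Big)^{c_{d-m}}\ \mu^{c_d}\ \prod_{j=1}^d\sigma_j^a\ \prod_{m=0}^{d-1}\Big(\frac{\sigma_m}{\sigma_{m+1}}\Big)^{c_{d-m}}\ .
$$
By \eqref{scales} and \eqref{sizes} this gives
$$
\cA(N)\lessapprox N^{c_d/2}\prod_{m=0}^{d-1}\Big(\frac{\sigma_m}{\sigma_{m+1}}\Big)^{2c_{d-m}+ma}\ .
$$
For $0\le m\le d-1$ one has
$$
2c_{d-m}+ma=\max\Big\{ma,\ (2d-m)a-\frac4p\Big\}\le\max\{(d-1)a,\ 2c_d\}\ .
$$
The ratios $\sigma_m/\sigma_{m+1}$ are at least $1$, and their product is $\lessapprox N^{1/4}$. Hence $\cA(N)\lessapprox N^{s(p)}$, which proves \eqref{goal}.
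\end{proof}

\begin{proof}[Proof of Corollary \ref{nls}]
We have $2\ell\ge2(d+5)/(d+1)$. Choose $p>2\ell$ with $s>\frac d2-\frac2p$. By \eqref{goal}, Theorem \ref{loc} and Bernstein's inequality, $\|e^{-itH}f\|_{L^p_tL^\infty_x}\lesssim\|f\|_{H^s}$. On a time interval $[0,\tau]$ one has
$$
\big\||u|^{2\ell}u\big\|_{L^1_tH^s}\lesssim\tau^{1-2\ell/p}\|u\|_{L^p_tL^\infty_x}^{2\ell}\|u\|_{L^\infty_tH^s}\ ,
$$
with the corresponding bound for differences. As in \cite{BGT04}, for small $\tau$ the Duhamel map is a contraction on a ball of $C_tH^s\cap L^p_tL^\infty_x$. This gives existence, uniqueness in that space, and Lipschitz dependence on the data.
\end{proof}

\section{Optimality by quasi-modes}\label{s:quasi}

In this section we prove Theorem \ref{sharp}. Now $N$ is any large integer, and we use the original coordinates.

Conservation of the $L^2$ norm gives $s\ge0$. Let $f=\sum_\xi\chi(\xi/N)e^{i\xi\cdot x}$. Since $\|Hf\|_{L^2}\lesssim N^2\|f\|_{L^2}$, for $t\le cN^{-2}$ a fixed fraction of the mass of $e^{-itH}f$ stays in a ball of radius $C/N$. H\"older's inequality then gives $s\ge da-2/p$. Thus $s\ge c_d$.

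For the second bound we use quasi-modes concentrated near closed geodesics; for $d=2$ compare \cite{LNS}. Write $x=(y,x_d)$. The gauge transformation with the periodic phase $\int_0^{x_d}(A_d(y,\tau)-\bar A(y))\,d\tau$ reduces us to the case $A_d=\bar A(y)$. Put $\Phi:=\bar A-\min\bar A\ge0$. Then
$$
H_N:=e^{-iNx_d}He^{iNx_d}-N^2-2N\min\bar A=2ND_d+2N\Phi+H\ .
$$
On functions of $y$, the operator $H$ acts as $-\Delta_y+B'$, where $B'$ is symmetric, of first order in $y$, with smooth coefficients depending on $(y,x_d)$. Let $\bar B$ be obtained by averaging these coefficients in $x_d$. Let $\psi$ be a normalized ground state on $\T^{d-1}$:
\begin{equation}\label{ground}
(-\Delta_y+2N\Phi+\bar B)\psi=\lambda\psi\ .
\end{equation}
A test function of width $N^{-1/4}$ at a zero of $\Phi$ shows that $-C\le\lambda\lesssim N^{1/2}$. Hence
\begin{equation}\label{en1}
\|\nabla\psi\|_{L^2}^2+N\int\Phi|\psi|^2\lesssim N^{1/2}\ .
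\end{equation}
Multiply \eqref{ground} by $\Phi\bar\psi$, integrate, and take the real part. Using \eqref{en1} we get
\begin{equation}\label{en2}
\int\Phi|\nabla\psi|^2+N\int\Phi^2|\psi|^2\lesssim1\ .
\end{equation}
In particular $\|\Phi\psi\|_{H^1}\lesssim1$, so \eqref{ground} gives $\|\psi\|_{H^3}\lesssim N$. It also gives $\|\psi\|_{H^j}\lesssim N^{j/2}$ for all $j$.

The function $F:=(H_N-\lambda)\psi=(B'-\bar B)\psi$ has zero average in $x_d$. So we can define $\psi_1:=-(2ND_d)^{-1}F$. Then $\|\psi_1\|_{L^2}\lesssim N^{-3/4}$ and, by \eqref{en2},
\begin{align*}
\|(H_N-\lambda)(\psi+\psi_1)\|_{L^2}&=\|(2N\Phi+H-\lambda)\psi_1\|_{L^2}\\
&\lesssim\|\Phi\nabla\psi\|_{L^2}+N^{-1}\|\psi\|_{H^3}+1\lesssim1\ .
\end{align*}
Let $f:=e^{iNx_d}\psi$. By Duhamel's formula, $e^{-itH}f$ differs from a unimodular multiple of $f$ by $O(|t|+N^{-3/4})$ in $L^2$.

By \eqref{en1}, at least half of the mass of $f$ lies in the set $\{\Phi\le CN^{-1/2}\}$. This set has measure $\lesssim N^{-(d-1)/4}$, because $\bar A$ is a Morse function. H\"older's inequality gives
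$$
\|e^{-itH}f\|_{L^p(\T^d)}\gtrsim N^{(d-1)a/4}\qquad\text{for }0\le t\le c\ ,
$$
with $c>0$ independent of $N$. Since $\|f\|_{H^s}\lesssim N^s$, we conclude that $s\ge\frac{d-1}4a$. \qed

\appendix

\section{Technical lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{geom}]
The $\varrho_j$ are minima over decreasing sets, each of which contains a coordinate vector. This gives $\varrho_1\le\dots\le\varrho_d\le|\xi|$. Let $v_j$ be the component of $k_j$ orthogonal to $E_{j-1}$, multiplied by the Gram determinant of $k_1,\dots,k_{j-1}$. By Cramer's rule $v_j$ is an integer combination of $k_1,\dots,k_j$, with coefficients $O(K^{2d-2})$. Hence $1\le|v_j|\le K^{C_0}$, and $|\xi\cdot v_i|\lesssim K^{2d-2}\varrho_j$ for $i\le j$. The bound on $\pi_{E_j}\xi$ follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{packets}]
A direct computation gives Item 1, with
$$
\tilde W(t,x)=W(t,X+x)-W(t,X)-x\cdot\nabla W(t,X)\ .
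$$
By \eqref{subq}, $|\nabla\tilde W|\lesssim|x|$ and the higher derivatives of $\tilde W$ are bounded. So the commutator of $x^\alpha\partial^\beta$ with $-\Delta+\tilde W$ is a combination, with bounded coefficients, of operators of the same form and of degree at most $|\alpha|+|\beta|$. Item 2 follows from the $L^2$ energy estimate and Gronwall's lemma.

For Item 3, let $X_*$ and $\Xi_*$ be the suprema of $|\delta x|$ and $|\delta\xi|$ on $[-1,1]$. The equations of motion give $\Xi_*\le|\delta\xi(0)|+X_*/16$ and $X_*\le|\delta x(t)|+4\Xi_*$. Thus $X_*\le2|\delta x(t)|+8|\delta\xi(0)|$. Together with $|\delta\xi(t)-\delta\xi(0)|\le X_*/16$, this proves \eqref{two}.
\end{proof}

\end{document}
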